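\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cyl}{\mathrm{cyl}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capp}{cap}

\begin{document}
\title{Ricci flow and positive scalar curvature on foliations}
\author{Claude}
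\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed manifold admits a metric of positive scalar curvature if it has a foliation by $3$-dimensional leaves of positive scalar curvature. No assumption is made on the codimension, the holonomy, the fundamental group or spin structures. As a corollary, the question whether leafwise positive scalar curvature implies positive scalar curvature has an affirmative answer for all manifolds of dimension at most $4$. The proof runs Ricci flow through singularities along the leaves, together with a heat flow for the transverse geometry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed smooth manifold with a smooth foliation $\F$. We say that $\F$ \emph{has positive scalar curvature} if some inner product on $T\F$ induces a metric of positive scalar curvature on every leaf. The subject of this paper is the following longstanding problem.

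\begin{question}[see \cite{Zh,Gr}]\label{q}
If $\F$ has positive scalar curvature, does $X$ admit a Riemannian metric of positive scalar curvature?
\end{question}

\noindent
The answer is yes if the normal bundle has a holonomy invariant metric, since one can then expand the transverse directions. Most foliations have no such metric. For these, Connes proved that $\widehat A(X)=0$ when $X$ is oriented and $T\F$ is spin \cite{Co}. Zhang proved that the Lichnerowicz--Hitchin invariant vanishes when $X$ is spin, and that $X$ cannot be a torus \cite{Zh}. Combined with \cite{GL,St}, his result answers Question~\ref{q} for simply connected manifolds of dimension at least $5$. Enlargeability obstructions were extended to foliations in \cite{BH}, and we refer to \cite{Gr} for further discussion. These results show that index obstructions vanish. They do not produce a metric when the fundamental group is arbitrary, or in dimension $4$, where other obstructions exist.

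Leaves of positive scalar curvature can first be noncompact in dimension $3$. We settle this case.

\begin{theorem}\label{main}
Let $X$ be a closed manifold with a smooth foliation whose leaves are $3$-dimensional. If the foliation has positive scalar curvature, then $X$ admits a metric of positive scalar curvature.
\end{theorem}

\begin{corollary}\label{cor}
Question~\ref{q} has an affirmative answer whenever $\dim X\leq4$.
\end{corollary}

\noindent
In particular, Seiberg--Witten invariants obstruct foliations of positive scalar curvature. For example, let $Y=K3\,\#\,2\,\overline{CP^2}$ and $X=Y\,\#\,13(S^1\times S^3)$. Then $\chi(X)=0$, so $X$ has codimension one foliations \cite{Th}. None has positive scalar curvature: otherwise Theorem~\ref{main} and surgery on circles \cite{GL} would give $Y$ a metric of positive scalar curvature, contradicting \cite{Wi}. Here neither $X$ nor the foliation is spin, and $\pi_1(X)$ is free.

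Our method is adapted from Bamler and Kleiner's work on the Generalized Smale Conjecture \cite{BK23}. They use the uniqueness of Ricci flow through singularities to attach to a metric a canonical, continuously varying, partially defined metric on the initial manifold. They then extend it over the part that the flow has lost. We do this on all leaves of a foliation at once, where being canonical is what allows the result to descend to $X$. Their extension step uses Hatcher's theorem. Ours is a backward induction in time, an idea used for closed $3$-manifolds in \cite{Ma,BK19}, combined with a version of the Gromov--Lawson construction \cite{GL}. Ricci flows with singularities on open $3$-manifolds were constructed earlier in \cite{BBM,La}.

We do not answer Question~\ref{q} for leaves of dimension at least $4$. There a canonical flow through singularities is available only under much stronger curvature assumptions; see \cite{Ha}.

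\subsection*{Informal sketch of proof}
Choose a metric on the normal bundle of $\F$. Along a leaf, the logarithm of the length of a parallel normal vector is a Lipschitz function $\psi$. If the derivatives of these functions are small compared with the scalar curvature $R$ of the leaves, then expanding the transverse directions gives $X$ positive scalar curvature. The precise requirement is that a weighted scalar curvature $Q(g,\psi)$ be positive. Rescaling does not help, because $R$ and $|\nabla\psi|^2$ scale in the same way.

Ricci flow separates the two quantities. It drives $R$ to infinity in finite time, whereas $\sup|\nabla\psi|$ does not increase if $\psi$ evolves by the heat equation; compare \cite{MT}. Hence $Q>0$ wherever the curvature has become large. We would like to stop each point when this happens, and pull the metric and the function back to time zero.

In a neck this works, because the stopping time varies slowly. It fails at a cap whose curvature is decreasing, as after a neckpinch. The tip of such a cap has already been stopped, while the points around it go on to evolve for a long time. We therefore work backward from the extinction time. When such a cap appears, we attach it to the metric already constructed by a long thin neck. Along this neck the earlier value of $\psi$ can be interpolated with the later one at negligible cost.

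Each step is given by a formula that respects isometries and is continuous under pointed limits. The outcome is a leafwise metric on $X$, together with new functions $\psi$, for which $Q>0$ everywhere.

\section{Preliminaries}

\subsection{Weighted scalar curvature}
Fix the codimension $q\geq1$. For a metric $h$ and a function $\psi$, put
\[
Q(h,\psi):=R_h-\Delta_h\psi-(q+1)|d\psi|_h^2 .
\]
Let $N=TX/T\F$. The Bott connection on $N$ is flat along the leaves, so parallel sections over plaques foliate $N\setminus0$. We call an object on a foliated manifold \emph{leafwise smooth} if its derivatives of all orders along the leaves exist and are continuous in foliation charts.

\begin{lemma}\label{criterion}
Let $h$ be a leafwise smooth metric on $T\F$, and let $\Psi:N\setminus0\to\R$ be leafwise smooth, with $\Psi(\lambda v)=\Psi(v)+2q\log|\lambda|$ for $\lambda\neq0$. Suppose that $Q(h,\Psi\circ v)>0$ for every nonzero parallel section $v$ over a plaque. Then $X$ admits a metric of positive scalar curvature.
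\end{lemma}

\begin{proof}
Let $(x,y)$ be a foliation chart, with $y\in\R^q$ constant on plaques. For a metric $k$ on $N$, written as a matrix in this chart, let
\[
S(h,k):=R_h-\Delta\log\det k-\tfrac14|d\log\det k|^2-\tfrac14|k^{-1}dk|^2,
\]
where derivatives are taken along plaques. This is the scalar curvature of $h(x,y_0)+k_{ab}(x,y_0)\,dy^ady^b$. Suppose that $h,k$ are smooth, and choose a complement of $T\F$. The substitution $y=y_0+\eps y'$ shows that the scalar curvature of $h\oplus\eps^{-2}k$ converges uniformly to $S(h,k)$ as $\eps\to0$. Leafwise smooth tensors can be approximated by smooth ones, together with two leafwise derivatives. So it suffices to find a leafwise smooth $k$ with $S(h,k)>0$.

We use a variant of the Binet--Legendre construction \cite{MaT}. Put $n=q+2$, $u=\Psi/2q$, and
\[
\Sigma:=\int_{S^{q-1}}v\otimes v\;e^{-nu(v)}\,dv=n\int_{\{u\leq0\}}v\otimes v\,dv,\qquad k^{-1}:=(\det\Sigma)^{-1/n}\,\Sigma .
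\]
A linear change of coordinates $E$ replaces $\Sigma$ by $|\det E|\,E\Sigma E^T$. Hence $k$ is independent of the chart, and at a given point we may assume that $\Sigma$ is the identity matrix. Then $dm=e^{-nu}dv$ has mass $q$. Let $I=\int|du|^2dm$. The Cauchy--Schwarz inequality gives $|d\Sigma|^2\leq n^2I$ and $|\tr d\Sigma|^2\leq qn^2I$. Since $\log\det k=-\frac2n\log\det\Sigma$, we get
\[
-\Delta\log\det k=-2\int\Delta u\,dm+2nI-\tfrac2n|d\Sigma|^2\geq-2\int\Delta u\,dm .
\]
Moreover $\frac14|d\log\det k|^2\leq qI$ and $|k^{-1}dk|^2\leq|d\Sigma|^2\leq n^2I$. Therefore
\[
S(h,k)\geq\frac1q\int\Big(R_h-\Delta\Psi-\frac{4q+n^2}{16q}|d\Psi|^2\Big)dm\geq\frac1q\int Q(h,\Psi\circ v)\,dm>0.\qedhere
\]
\end{proof}

\subsection{Singular Ricci flows}
We use the terminology of \cite[Section 2]{BK23}. A \emph{Ricci flow spacetime} $\M$ is a $4$-manifold with a time function $\mathfrak t$, a vector field $\partial_t$ with $\partial_t\mathfrak t=1$, and a metric $g$ on $\ker d\mathfrak t$ with $\mathcal L_{\partial_t}g=-2\Ric$. Our spacetimes are orientable and defined over the time interval $[0,2]$. Time slices are denoted by $\M_t$, and may be empty. If the trajectory of $\partial_t$ through $x$ reaches time $t$, we say that $x$ \emph{survives} until time $t$, and write $x(t)$ for the point reached.

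The spacetime is \emph{$0$-complete} if trajectories of $\pm\partial_t$, and curves of finite length in time slices, have limits whenever the curvature stays bounded along them. A point has an \emph{$\eps$-canonical neighborhood} if its pointed time slice is $\eps$-close, after rescaling, to a pointed time slice of a $\kappa$-solution.

\begin{theorem}\label{known}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item {\rm(Existence \cite{KL}; see also \cite[Section 2]{BK23})} Every closed orientable Riemannian $3$-manifold is the initial slice of a $0$-complete Ricci flow spacetime that is $\kappa$-noncollapsed below a scale $r_0$, and in which, for each $\eps>0$, all points with $|{\Rm}|>r(\eps)^{-2}$ have $\eps$-canonical neighborhoods. The numbers $\kappa$, $r_0$, $r(\eps)$ depend only on $\eps$ and on bounds for the initial curvature and injectivity radius.
\item {\rm(Uniqueness \cite[Theorem 1.3]{BK22})} There is $\eps_{\rm can}>0$ with the following property. Suppose two $0$-complete Ricci flow spacetimes have $\eps_{\rm can}$-canonical neighborhoods wherever $|{\Rm}|$ exceeds some constant. Then every isometry of their initial slices extends uniquely to an isometry of the spacetimes.
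\item {\rm(Models \cite{Pe,Br})} For fixed $\kappa$, the pointed $3$-dimensional $\kappa$-solutions with $R=1$ at the basepoint form a compact set. There is a universal $\kappa$ that works for all those that are not round. A compact $\kappa$-solution has positive sectional curvature. A noncompact one is the shrinking cylinder, a quotient of it, or a Bryant soliton.
\end{enumerate}
\end{theorem}

It is important for us that the uniqueness theorem (b) does not assume the initial slices to be compact.

\subsection{Controlled flows}
Let $K=(K_j)_{j\geq0}$ be a sequence of positive numbers. A complete connected orientable $3$-manifold is \emph{$K$-bounded} if its injectivity radius is at least $K_0^{-1}$ and $|\nabla^j\Rm|\leq K_j$ for all $j$.

Every $K$-bounded manifold $L$ is a pointed smooth limit of closed $K'$-bounded manifolds, where $K'$ depends only on $K$. Indeed, the chopping construction of \cite{CG} gives a function $f:L\to[-1,1]$ that equals $1$ on any prescribed ball and $-1$ outside a compact set, and whose derivatives are bounded above, and $|f|+|\nabla f|$ below, in terms of $K$. A component of $\{y^2=f(x)\}\subset L\times\R$ is then a closed $K'$-bounded manifold containing that ball isometrically.

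Fix $K$. Convergence of pointed spacetimes $(\M^i,x_i)\to(\M,x)$ will always mean smooth convergence on compact subsets of a connected $0$-complete limit, through time-preserving embeddings. A \emph{controlled flow} is a limit of flows from Theorem~\ref{known}(a) with closed $K'$-bounded initial slices.

We record the usual consequences of canonical neighborhoods, noncollapsing and Shi's estimates. On a controlled flow, $R\geq-C$ and $|{\Rm}|\leq C(1+|R|)$. There are a universal constant $C_0$ and a constant $R_*=R_*(K)$ such that
\begin{equation}\label{deriv}
|\nabla R|\leq C_0R^{3/2},\qquad|\partial_tR|\leq C_0R^2\qquad\text{where }R\geq R_* .
\end{equation}
Each point $x$ has a parabolic neighborhood of radius $C^{-1}(1+|R(x)|)^{-1/2}$, cut off at times $0$ and $2$, that is a relatively compact product with uniformly bounded geometry at this scale. By the Cheeger--Gromov argument, as in \cite{KL}, \emph{every sequence of pointed controlled flows with $R(x_i)$ bounded subconverges to a controlled flow.} Since limits are $0$-complete, paths from $x_i$ with bounded length and bounded scalar curvature persist in the limit.

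\begin{lemma}[Blow-up limits]\label{blowup}
Let $x_i$ be points in controlled flows, with $\mathfrak t(x_i)\leq3/2$ and $R(x_i)\to\infty$. Rescale so that $R(x_i)$ converges to a positive number. Then a subsequence of the pointed time slices converges to a slice of a $\kappa$-solution. The flows converge forward in time for as long as this model flow remains smooth.
\end{lemma}

\begin{proof}
The first assertion follows from Theorem~\ref{known}(a) and (c). Suppose that the slices converge at some time, and that the model has $R\leq\Lambda$ at that time. By \eqref{deriv} and $0$-completeness, the flows subconverge for a further time $(2C_0\Lambda)^{-1}$ to a complete flow of bounded curvature. This is the model flow, by \cite{CZ}. Now iterate.
\end{proof}

\subsection{The Bryant soliton}\label{bryant}
The following facts are standard; see \cite{Bry}. Normalized so that $R=1$ at its tip, the Bryant soliton is
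\[
g_B=f(z)^4g_\cyl,\qquad g_\cyl=dz^2+g_{S^2},\qquad(z,\omega)\in\R\times S^2 .
\]
Here $y=e^z\omega\in\R^3$ is a smooth coordinate, the tip is $y=0$, and $fe^{-z/2}$ is a smooth positive function of $y$. The sectional curvature is positive, and equals $1/6$ at the tip. The scalar curvature $R_B(z)$ has a nondegenerate maximum at the tip and no other critical point, and it tends to $0$ at infinity. It does not decrease along trajectories of $\partial_t$. Rescaled about points going to infinity, the flow converges to the shrinking cylinder.

For a function $F(z)>0$ put $LF:=2F-8F''$, so that $F^4g_\cyl$ has scalar curvature $F^{-5}LF$. With $\mu(z):=\min(1,e^{2z})$, we have
\begin{equation}\label{f}
0<f'<f/2,\qquad C^{-1}\mu f\leq Lf\leq C\mu f,\qquad f-2f'\leq C\mu f .
\end{equation}
As $z\to\infty$, we have $f'/f\to0$, $Lf/f\to2$ and $R_B'/R_B\to0$.

\section{The canonical flow of a leaf}

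In this section we attach a flow and a solution of the heat equation to a $K$-bounded manifold with a Lipschitz function. We also show that they depend continuously on these data.

\begin{lemma}[Maximum principle]\label{mp}
Let $U$ be a smooth function on a controlled flow with $\M_0\neq\emptyset$. Suppose that $(\partial_t-\Delta)U\leq0$, that $U\leq C(1+|R|)^{1/2}$, and that each derivative of $U$ is bounded on each set $\{R\leq\Lambda\}$. Then $\sup U=\sup_{\M_0}U$.
\end{lemma}

\begin{proof}
For $\eps>0$ let $V=U-\eps(R+\mathfrak t)$. Then $V$ is bounded above, and $(\partial_t-\Delta)V\leq-\eps$ because $(\partial_t-\Delta)R=2|{\Ric}|^2$. Along a maximizing sequence for $V$ the scalar curvature is bounded. So parabolic neighborhoods of these points subconverge, together with $V$, and the limit function attains its maximum. By the differential inequality this happens at time $0$. Thus $\sup V=\sup_{\M_0}V$. Let $\eps\to0$.
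\end{proof}

\begin{lemma}\label{heat}
Let $\M$ be a controlled flow with $\M_0\neq\emptyset$, and let $\psi_0$ be a function on $\M_0$ with $|\nabla^j\psi_0|\leq b_j$ for all $j\geq1$. Then $\psi_0$ extends uniquely to a solution $\psi$ of $\partial_t\psi=\Delta\psi$ with bounded spatial gradient. For constants $C_j$ depending only on $K$ and $(b_j)$,
\begin{equation}\label{psi}
|\nabla^j\psi|\leq C_j(1+|R|)^{(j-1)/2},\qquad j\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
For a solution $\psi$, Bochner's formula gives $(\partial_t-\Delta)|\nabla\psi|^2=-2|\nabla^2\psi|^2$. Hence $U=(1+|\nabla\psi|^2)^{1/2}$ is a subsolution.

Assume first that $\psi_0$ is bounded, and let $Z\subset\M$ be compact. Divide $[0,2]$ into intervals so short that, over each of them, a neighborhood of $Z$ lies in a compact product domain with smooth lateral boundary. Solve the Dirichlet problem on these domains in succession, starting each time from the previous final value extended by zero. This gives a solution near $Z$ with the right initial values, bounded by $\sup|\psi_0|$. Exhausting $\M$ and using interior estimates, we obtain a bounded solution with $|\nabla\psi|\leq C(1+|R|)^{1/2}$. Lemma~\ref{mp}, applied to $U$, improves this to $|\nabla\psi|\leq b_1$. Interior estimates for $d\psi$ then give \eqref{psi}.

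In general, apply this to $i\arctan(\psi_0/i)$. The estimates \eqref{psi} are uniform in $i$, and $\M$ is connected, so the solutions subconverge.

If $\psi$ is the difference of two solutions with bounded gradient, then Lemma~\ref{mp} gives $U\leq1$. So $\nabla\psi=0$, hence $\partial_t\psi=0$, and $\psi=0$ by connectedness.
\end{proof}

\begin{proposition}\label{canonical}
Every $K$-bounded manifold $L$ is the initial slice of a controlled flow $\M(L)$, unique up to a unique isometry. If $R\geq1$ on $L$, then $\M(L)_t=\emptyset$ for $t>3/2$.

Suppose that $(L_i,x_i,\psi_{0,i})\to(L,x,\psi_0)$ smoothly, where the manifolds are $K$-bounded and the functions are as in Lemma~\ref{heat}, with fixed $(b_j)$. Then the pointed flows $\M(L_i)$, with the solutions $\psi_i$, converge to $\M(L)$ with the solution $\psi$.
\end{proposition}

\begin{proof}
We begin with an observation. Suppose that controlled flows $(\M^i,x_i)$, with $\M^i_0$ connected and $x_i\in\M^i_0$, converge to $(\M,x)$. We claim that $\M_0$ is the pointed limit of the $\M^i_0$. That limit is a component of $\M_0$, so we need only exclude other components. Apply Lemma~\ref{heat} to a smoothing of $d(x_i,\cdot)$ with uniformly bounded derivatives. Any $y\in\M_0$ is joined to $x$ by a path in $\M$. By \eqref{psi}, the solutions change by a bounded amount along the corresponding paths in $\M^i$. So the points corresponding to $y$ stay at bounded distance from $x_i$ in $\M^i_0$, which proves the claim.

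For existence, approximate $L$ by closed $K'$-bounded manifolds and take a limit of their flows. Uniqueness is Theorem~\ref{known}(b). If $R\geq1$ on $L$, then Lemma~\ref{mp} for $U=-R$ gives $R\geq1$ everywhere. The function $1/R+2\mathfrak t/3$ is then a bounded subsolution, so it is at most $1$. This gives extinction.

For the last assertion, every subsequence has a further subsequence converging to a controlled flow with initial slice $L$, and to a solution with bounded gradient and initial value $\psi_0$. Both are unique.
\end{proof}

\section{Extending metrics backward in time}

Fix $K$ and the constants $C_j$. A \emph{controlled pair} $(\M,\psi)$ is a controlled flow with $\M_t=\emptyset$ for $t>3/2$, together with a solution of the heat equation satisfying \eqref{psi}. Pointed controlled pairs with $R(x_i)$ and $\psi(x_i)$ bounded subconverge to controlled pairs.

\begin{definition}
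A rule that assigns to each controlled pair a metric $h$ and a function $\phi$ on $\M_t$ is \textbf{natural} if:
\begin{itemize}
\item $h$ does not depend on $\psi$, and adding a constant to $\psi$ adds the same constant to $\phi$;
\item the rule commutes with isometries of spacetimes;
\item if pointed controlled pairs with basepoints at time $t$ converge, then $(h,\phi)$ converges smoothly near the basepoints.
\end{itemize}
For rules with a parameter $\tau\in[0,1]$ we require joint continuity in $\tau$.
\end{definition}

This section is devoted to the following result.

\begin{proposition}\label{extend}
There is a natural rule that assigns to each controlled pair a metric $\hat g$ and a function $\hat\psi$ on $\M_0$ with $Q(\hat g,\hat\psi)>0$.
\end{proposition}

We will construct such a pair on a decreasing sequence of time slices, requiring it to agree with $(g,\psi)$ where the curvature is large. Passing to an earlier slice enlarges the region of agreement in necks, but may lose it on caps. Two local lemmas restore it. The first produces agreement on a tiny ball. It is a variant of the logarithmic cutoff argument for local flexibility; compare \cite{BaH}.

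\begin{lemma}[Agreement near a point]\label{point}
Let $B\subset\R^3$ be a closed ball centered at $0$. Let $\mathcal P$ be a $C^\infty$-compact, $O(3)$-invariant set of quadruples $(g,\psi,h,\phi)$ of metrics and functions on $B$, such that the standard coordinates are normal for $g$ at $0$, and $Q(g,\psi)>0$. Let $\mathcal P_0\subset\mathcal P$ be a closed subset on which $Q(h,\phi)>0$.

Then there are $\nu>0$ and pairs $(h_s,\phi_s)$, $s\in[0,1]$, given by continuous $O(3)$-equivariant formulas in $s$ and the quadruple, such that:
\begin{enumerate}[label=(\alph*)]
\item $(h_s,\phi_s)=(h,\phi)$ near $\partial B$, and everywhere if $s=0$ or $(h,\phi)=(g,\psi)$.
\item On $B(0,\nu)$ we have $h_1=g$, and $\phi_1-\psi$ is constant.
\item $Q(h_s,\phi_s)>0$ for quadruples in $\mathcal P_0$.
\end{enumerate}
The formula for $h_s$ involves only $g$ and $h$. The formula for $\phi_s$ commutes with adding the same constant to $\psi$ and $\phi$.
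\end{lemma}

The second lemma inserts a copy of an entire cap into a small ball. We use the notation of Subsection~\ref{bryant}. Let $|\cdot|_j$ be the pointwise sum of the norms of the covariant derivatives of order at most $j$ with respect to $g_\cyl$. Let $\Delta_0=\Delta_\cyl+\partial_z$, which is $|y|^2$ times the Euclidean Laplacian, and let $D_\ell(y)=e^{-\ell}y$. We say that $(g,\psi)$ is \emph{$\delta$-close to the soliton} on a ball about $y=0$ if $g=f^4(g_\cyl+e)$ there, with
\begin{equation}\label{close}
|e|_2\leq\delta\mu,\qquad|\psi-\psi(0)|_2\leq\delta\sqrt\mu,\qquad|\Delta_0\psi|\leq\delta\mu .
\end{equation}
On a fixed ball this holds if $g$ and $g_B$ have the same exponential map at $0$, and $(g,\psi)$ is sufficiently $C^\infty$-close to $(g_B,\mathrm{const})$.

\begin{lemma}[Inserting a cap]\label{insert}
There are $\Lambda,\delta>0$, depending only on $q$, with the following property. Let $z_0\geq\Lambda$, and let $(g,\psi)$ be $\delta$-close to the soliton on $\{z\leq z_0+\Lambda\}$. Then for $\ell\geq0$, $s\in[0,1]$ and $c\in\R$ there are smooth pairs $(g_{\ell,s},\psi_{\ell,s,c})$ on this ball, given by continuous $O(3)$-equivariant formulas in all the data, such that:
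\begin{enumerate}[label=(\alph*)]
\item The pair equals $(g,\psi+c)$ on $\{z\geq z_0+\Lambda-\ell/1000\}$, and everywhere if $s=0$ or $\ell=c=0$.
\item If $s=1$, its pullback by $D_\ell$ equals $(g,\psi)$ on $\{z\leq z_0\}$.
\item It has $Q>0$ if $c=0$, or if $\ell$ exceeds a constant depending only on upper bounds for $z_0$ and $|c|$.
\end{enumerate}
The metric does not depend on $\psi$ or $c$, and the formula for the function commutes with adding constants to $\psi$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{extend} assuming Lemmas~\ref{point} and~\ref{insert}]
We will choose constants $\theta,A,D,a,\rho$, in this order. We rescale all flows parabolically by $\rho^{-2}$, and from now on curvature, distance and time refer to the rescaled flows.

\medskip\noindent\emph{The constants $\theta$ and $A$.}
Fix $\theta\in(0,\frac1{10})$ with $C_0\theta\leq\frac1{10}$, and put $\alpha=\theta/4$. For small $\rho$, \eqref{deriv} shows that every point with $R\leq2$ survives for a further time $\theta$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[1+\alpha,\infty)$.

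Choose $A>16$ so large that every Bryant soliton $(g_t)$ with tip curvature $R_0\geq A/8$ has the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item If $R(x)\geq1$ at time $0$, then $R(x(\theta))>1+3\alpha$.
\item For all $\sigma,w\in[0,1]$, the metric $x\mapsto g_{\sigma\theta(1-w\chi(R(x)))}(x)$ has positive scalar curvature.
\item The number $z_0=z_0(R_0)$ defined by $R_0R_B(z_0)=1+\frac32\alpha$ satisfies $z_0\geq\Lambda$ and $R_0R_B(z_0+\Lambda)>1+\frac54\alpha$.
\end{enumerate}
Such an $A$ exists because, as $R_0\to\infty$, the region $\{1\leq R\leq2\}$ approaches the shrinking cylinder. There $R$ is constant in space and $\partial_tR=R^2$. For (A1) at points with $R>2$, use that $R$ does not decrease along trajectories.

\medskip\noindent\emph{Tips and caps.}
For a component $C$ of a time slice, let $d(C)=\diam(C)\sup_C|R|^{1/2}$ if $C$ is compact, and $d(C)=\infty$ otherwise. Let $\U_t\subset\M_t$ be the union of the components with $d(C)\geq D$ or $\sup_CR\leq\frac12$. Membership in $\U_t$ is preserved by pointed limits. A \emph{tip} is a point $p\in\U_t$ with $1\leq R(p)\leq5A$ and $\nabla R(p)=0$, at which all sectional curvatures exceed $R(p)/12$. Its \emph{cap}, $\capp(p)$, is the component of $\{R\geq1\}\cap\M_t$ containing $p$.

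We will use the following principle. Suppose that $D_i\to\infty$ and $\rho_i\to0$, and that $x_i\in\U_{t_i}$ satisfies $1\leq R(x_i)\leq5A$. The limit in Lemma~\ref{blowup} cannot be compact. So it is a cylinder, a quotient of a cylinder, or a Bryant soliton. By \eqref{psi}, the functions $\psi-\psi(x_i)$ converge smoothly to $0$.

If the $x_i$ are tips, the limit must be a Bryant soliton based at its tip. So for large $D$ and small $\rho$, the flow near any tip is as close to a Bryant soliton as we like, on as large a ball as we like, for time $\theta$. In particular:
\begin{itemize}
\item Caps have diameter bounded in terms of $A$ and survive for time $\theta$. Each contains just one critical point of $R$, a nondegenerate maximum.
\item Limits of tips are tips. Conversely, a tip with $1<R(p)<5A$ in a limit of the sets $\U_t$ is a limit of tips.
\item Suppose $R(p)\geq A/8$, and let $z_0=z_0(R(p))$. Identify a neighborhood of $p$ with a ball in the soliton, using the exponential maps of $R(p)g$ and $g_B$. This is canonical up to $O(3)$. Then $(R(p)g,\psi)$ is $\delta$-close to the soliton on $\{z\leq z_0+\Lambda\}$, and by (A3)
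\begin{equation}\label{window}
\begin{gathered}
\capp(p)\cap\{R\geq1+2\alpha\}\subset\{z\leq z_0\},\\
\{z\leq z_0+\Lambda\}\subset\capp(p)\cap\{R>1+\alpha\}.
\end{gathered}
\end{equation}
\end{itemize}

\medskip\noindent\emph{The stopping function.}
Fix a continuous function $w_0$, with values in $[0,1]$, that vanishes on $[1,A]$ and equals $1$ on $[2A,\infty)$. On $\U_t\cap\{R\geq1\}$, let $w=w_0(R(p))$ on each $\capp(p)$, and $w=1$ elsewhere. Put $\lambda=w\,\chi(R)$, extended by zero to $\U_t$. By the properties just listed, $\lambda$ is smooth on $\U_t$ and converges smoothly under pointed limits. Points with $\lambda<1$ survive until time $t+\theta$.

For $\sigma\in[0,1]$ define a pair $(g^{[\sigma]},\psi^{[\sigma]})$ on $\U_t$. Its value at $x$ is the value of $(g,\psi)$ at the point
\[
x\big(t+\sigma\theta(1-\lambda(x))\big),
\]
carried back to $x$ by the flow of $\partial_t$. This pair is smooth.

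Call $x\in\M_t$ \emph{deep} if $R(x)\geq1+2\alpha$ and $x$ does not lie in the cap of a tip with $R(p)<A/2$.

\begin{claim}\label{c1}
For large $D$ and small $\rho$, the following holds at each $x\in\U_t$. If $\lambda(x)>0$, then $Q(g^{[\sigma]},\psi^{[\sigma]})>0$ at $x$ for all $\sigma$. If $0<\lambda(x)<1$, then $x(t+\theta)$ is deep.
\end{claim}

\begin{proof}
Where $\lambda\equiv1$ locally, the pair is $(g,\psi)$, and $Q>0$ by \eqref{psi}. At the remaining points with $\lambda>0$ we have $1\leq R\leq2A$. Take a sequence of counterexamples $x_i$ of this kind, and pass to a limit as above.

If the limit is cylindrical, no cap comes within bounded distance of $x_i$. So $w=1$ near $x_i$, and $R(x_i)\leq1+\alpha$. The metrics $g^{[\sigma]}$ converge to a time slice of the cylinder, and $\liminf R(x_i(t+\theta))\geq(1-\theta)^{-1}>1+4\alpha$.

If the limit is a Bryant soliton, its tip curvature is at least $A$, since otherwise $w(x_i)=0$ for large $i$. The function $w$ takes only one value near $x_i$, so (A1) and (A2) apply to the limit.

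In both cases $Q>0$ at $x_i$, and $R(x_i(t+\theta))>1+2\alpha$, for large $i$. Finally, $x_i(t+\theta)$ cannot lie in the cap of a tip with $R(p)<A/2$. Such tips would stay at bounded distance and converge to a Bryant tip of curvature at most $A/2$, which neither limit contains.
\end{proof}

Now fix $D$. Call $x\in\M_t$ \emph{$a$-positive} if $R\geq a$ on the component of $\M\cap\{\mathfrak t\geq t\}$ containing $x$. This property depends only on the component of $x$ in $\M_t$. It passes to later points of the trajectory, and to pointed limits.

\begin{claim}\label{c2}
There is $a>0$ such that, for small $\rho$, every component $C$ with $d(C)\leq2D$ and $\sup_CR\geq\frac14$ is $a$-positive.
\end{claim}

\begin{proof}
Blow-up limits of such components at maximum points of $R$ are compact, and so have positive sectional curvature. It follows that, for small $\rho$, the sectional curvature of $C$ is at least $c(D)\sup_CR$ with $c(D)>0$. By \cite{Ham} and $0$-completeness, $C$ evolves smoothly until its curvature tends to infinity everywhere, and $\min R$ does not decrease. This evolution is open and closed in $\M\cap\{\mathfrak t\geq t\}$.
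\end{proof}

Fix $a$, and then fix $\rho$ so small that all of the above holds and, by \eqref{psi},
\begin{equation}\label{Qpos}
Q(g,\psi)>0\quad\text{wherever }R\geq a .
\end{equation}

\medskip\noindent\emph{The induction.}
We prove the following for $t=j\theta$, by downward induction on $j$. There is a natural rule giving pairs $(h^\tau,\phi^\tau)$ on $\M_t$, for $\tau\in[0,1]$, such that:
\begin{enumerate}[label=(\Roman*)]
\item $(h^\tau,\phi^\tau)=(g,\psi)$ if $\tau=0$, and at all deep points for every $\tau$.
\item $Q(h^\tau,\phi^\tau)>0$ if $\tau=1$, and at all $a$-positive points for every $\tau$.
\end{enumerate}
For large $j$ the slices are empty. For $j=0$, the pair $(h^1,\phi^1)$ proves the proposition, since the sign of $Q$ is scale invariant. Assume that $(h^\tau,\phi^\tau)$ has been constructed at time $t+\theta$. In the first two steps we work on $\U_t$.

\medskip\noindent\emph{Step 1: Pulling back.}
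Let $\Phi(x)=x(t+\theta)$. For $\tau\leq\frac12$, take the pair $(g^{[2\tau]},\psi^{[2\tau]})$. For $\tau\geq\frac12$, take
\[
\begin{cases}
(g^{[1]},\psi^{[1]})&\text{on }\{\lambda>0\},\\
(g^{[1]},\psi^{[1]})+\Phi^*\big(h^{2\tau-1}-g,\ \phi^{2\tau-1}-\psi\big)&\text{on }\{\lambda<1\}.
\end{cases}
\]
By Claim~\ref{c1} and (I), the formulas agree on the overlap of these two open sets. We denote the resulting path by $(H^\tau,\Theta^\tau)$.

Property (II) holds where $\lambda>0$ by Claim~\ref{c1}. Where $\lambda$ vanishes, it does so to infinite order. There the pair has the same $2$-jet as the pullback of $(g,\psi)$ from a later slice, or as $\Phi^*(h^{2\tau-1},\phi^{2\tau-1})$. So (II) follows from \eqref{Qpos} and the induction hypothesis. Moreover, the pair equals $(g,\psi)$ when $\tau=0$, and wherever $\lambda=1$. In particular,
\begin{equation}\label{frozen}
(H^\tau,\Theta^\tau)=(g,\psi)\ \text{ on }\{R\geq1+\alpha\},\text{ outside the caps with }R(p)<2A .
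\end{equation}

\medskip\noindent\emph{Step 2: Restoring agreement on caps.}
Fix continuous functions $s_1,s_2,s_3$ of $R(p)$ with values in $[0,1]$. We require that $s_1$ pass from $0$ to $1$ on $[A/8,A/4]$, that $s_2$ pass from $0$ to $1$ on $[A/4,A/2]$, and that $s_3$ pass from $1$ to $0$ on $[2A,4A]$. Each is constant on either side of its interval.

Consider all tips with $A/8\leq R(p)\leq4A$ in all controlled pairs, normalized by $\psi(p)=0$. In normal coordinates on a small ball of fixed radius about $p$, the quadruples $(g,\psi,H^\tau,\Theta^\tau)$ form a compact set, by naturality and the compactness of controlled pairs. Those with $\tau=1$ or with $p$ $a$-positive form a closed subset. Apply Lemma~\ref{point} at each such tip, with $s=s_1(R(p))$. This changes nothing if $\tau=0$, or if $R(p)\geq2A$. Then reparametrize the path on all of $\U_t$ so that it is constant for $\tau\leq\frac12$.

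Keeping the same notation, we still have (II) and \eqref{frozen}. In addition, for $A/4\leq R(p)\leq4A$,
\[
(H^\tau,\Theta^\tau)=(g,\psi+c)\quad\text{on }B(p,\nu).
\]
Here $c=c(p,\tau)$ is continuous and uniformly bounded, and it vanishes if $\tau\leq\frac12$ or $R(p)\geq2A$.

Choose $\ell_*$ large enough for Lemma~\ref{insert}(c) to apply to all these values of $c$ and $z_0$, and so large that $\{z\leq z_0+\Lambda-\ell_*/1000\}\subset B(p,\nu)$. Put
\[
\ell=\ell_*\,s_3(R(p))\min(1,2\tau),\qquad s=s_2(R(p)).
\]
Our pair equals $(g,\psi+c)$ on $\{z\leq z_0+\Lambda-\ell/1000\}$. Indeed, if $\tau\leq\frac12$ or $R(p)\geq2A$, then $c=0$, and the pair equals $(g,\psi)$ on $\{z\leq z_0+\Lambda\}$ by the reparametrization, or by \eqref{window} and \eqref{frozen}. Otherwise $\ell=\ell_*$. We may therefore replace the pair on this set by the pair $(g_{\ell,s},\psi_{\ell,s,c})$ of Lemma~\ref{insert}, rescaled by $R(p)^{-1}$. By part (c) of that lemma, this preserves (II).

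Next, let $\Xi$ be the flow of the vector field $-\xi(z-z_0)\partial_z$, where $\xi$ is a fixed cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[\Lambda/2,\infty)$. It is smooth at $p$, and $\Xi_\ell=D_\ell$ on $\{z\leq z_0\}$. Pull the pair back by $\Xi_{s\ell}$. This also preserves (II).

These modifications take place in disjoint caps and do not depend on the choice of frame at $p$. They are trivial when $\tau=0$, and at the ends of the ranges of $R(p)$ in which they are applied. So the resulting rule is natural on $\U_t$. If $A/2\leq R(p)\leq4A$, then $s=1$, and Lemma~\ref{insert}(b) shows that the new pair equals $(g,\psi)$ on $\{z\leq z_0\}$. Together with \eqref{window} and \eqref{frozen}, this proves (I) on $\U_t$.

\medskip\noindent\emph{Step 3: The remaining components.}
Fix continuous functions $\omega_1,\omega_2$ with values in $[0,1]$. Let $\omega_1=1$ on $[0,D]$ and $\omega_1=0$ on $[2D,\infty]$. Let $\omega_2=0$ on $(-\infty,\frac14]$ and $\omega_2=1$ on $[\frac12,\infty]$. For a component $C$ of $\M_t$, put $\omega(C)=\omega_1(d(C))\,\omega_2(\sup_CR)$. This is continuous under pointed limits, and equals $1$ outside $\U_t$.

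On a component $C\subset\U_t$, take the pair from Step 2 at parameter $(1-\omega(C))\tau$. On all other components take $(g,\psi)$. The two definitions agree in the limit where $\omega=1$, so the rule is natural. Property (I) persists. Components with $\omega>0$ are $a$-positive by Claim~\ref{c2}, so (II) holds as well. This completes the induction.
\end{proof}

It remains to prove the two local lemmas.

\begin{proof}[Proof of Lemma~\ref{point}]
We concatenate two deformations. The first is by diffeomorphisms. For $\sigma\in[0,1]$ let $k_\sigma=(1-\sigma)g+\sigma h$, and let $E_\sigma$ be the positive symmetric matrix with $E_\sigma^*k_\sigma=g$ at $0$. The maps $\exp_0^{k_\sigma}\circ E_\sigma$ form a path of germs of diffeomorphisms fixing $0$, starting at the identity. Multiply its velocity field by a fixed radial cutoff of small support, integrate, and pull back $(h,\phi)$ by the resulting isotopy. At the end, the standard coordinates are normal for $h$ near $0$. So we may assume that $h-g=O(r^2)$, where $r=|x|$. This deformation is trivial if $h=g$.

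For the second deformation, let $u=\psi-\phi-(\psi-\phi)(0)$ and $w=|\nabla u(0)|$. Let $r_0$ be the radius of $B$. For small $\eps>0$, choose a cutoff $\xi(r)$ with values in $[0,1]$ that equals $1$ near $0$, is supported in $\{r<\eps\}$, and satisfies $r|\xi'|+r^2|\xi''|\leq\eps$. Choose $\eta(r)$ that vanishes near $0$, increases to $1$ inside the interval on which $\xi=1$, remains $1$ up to $r_0/3$, and decreases to $0$ by $r_0/2$ in a way independent of $\eps$. Let $v(r)=\int_r^{r_0}\eta$, and put
\[
h_s=h+s\xi(g-h),\qquad\phi_s=\phi+s\xi u+sC_1\eps w\,v .
\]
Assertions (a) and (b) are immediate.

In what follows, the implied constants are uniform over $\mathcal P$. Scalar curvature at $0$ is linear in the second derivatives of a metric that is Euclidean to first order. Hence, on $\{r\leq\eps\}$,
\begin{align*}
R_{h_s}&=(1-s\xi)R_h(0)+s\xi R_g(0)+O(\eps),\\
d\phi_s&=(1-s\xi)\,d\phi(0)+s\xi\,d\psi(0)+O(\eps),\\
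\Delta\phi_s&\leq(1-s\xi)\Delta\phi(0)+s\xi\Delta\psi(0)+O(\eps)+s\eps w\big(C\eta/r+C_1\Delta v\big).
\end{align*}
The term $C\eta/r$ accounts for derivatives of $\xi$ multiplied by the linear part of $u$; note that $\eta=1$ on the support of $\xi'$. For small $r$ we have $\Delta v\leq-\eta/r$, and elsewhere $\Delta v\leq C$. Take $C_1=C$. Since $|\cdot|^2$ is convex, on $\{r\leq\eps\}$ we obtain
\[
Q(h_s,\phi_s)\geq\min\{Q(h,\phi)(0),\,Q(g,\psi)(0)\}-O(\eps).
\]
On the rest of $B$ we have $Q(h_s,\phi_s)\geq Q(h,\phi)-O(\eps)$. As $\mathcal P_0$ is compact, (c) holds for small $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{insert}]
Write $\zeta=z+\ell-z_0$ and $b=z_0+\Lambda-\ell/1000$. On $f,\mu,e,\psi$, a subscript $\ell$ will denote the pullback under $z\mapsto z+\ell$. Fix a smooth $\beta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fix a positive nonincreasing function $\gamma$, equal to $1$ on $(-\infty,1]$, with $|\gamma'|,|\gamma''|\leq\gamma/32$, and comparable to $e^{-\zeta/64}$ for $\zeta\geq0$. We take $\Lambda\geq3$ so large that $Lf\geq f$ and $f'\leq f/128$ on $[\Lambda,\infty)$. Define
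\begin{align*}
F&=f+s\,\beta(z-b+1)\,\gamma(\zeta)\,(f_\ell-f),\\
g_{\ell,s}&=F^4(g_\cyl+\tilde e),\qquad\tilde e=e+s\beta(\zeta)(e_\ell-e),\\
\psi_{\ell,s,c}&=\tilde\psi+c-sc\,\beta\Big(\frac{8(\zeta-1)}{\ell+1}\Big),\qquad\tilde\psi=\psi+s\beta(\zeta)(\psi_\ell-\psi).
\end{align*}
The ratio $f_\ell/f$ is smooth and positive at $y=0$. Near that point, $g_{\ell,s}$ is a combination of $g$ and $(D_\ell^{-1})^*g$ with smooth coefficients, so it is smooth. Assertions (a) and (b) follow from the formulas.

Let $m=LF/F$. We claim that, for large $\Lambda$ and a universal $C$,
\begin{equation}\label{margin}
\mu+s\mu_\ell\mathbf 1_{\{\zeta\leq1\}}\leq Cm,\qquad|1-2F'/F|\leq Cm,\qquad|F''|\leq CF .
\end{equation}
We have $F=(1-s)f+sF_1$, where $F_1$ is the function for $s=1$. We first check that $F_1$ satisfies
\begin{equation}\label{F1}
\mu F_1\leq C\,LF_1,\qquad|F_1-2F_1'|\leq C\,LF_1,\qquad|F_1''|\leq CF_1 .
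\end{equation}

On $\{\zeta\leq1\}$ we have $F_1=f_\ell$, and on $\{z\geq b\}$ we have $F_1=f$. In these regions \eqref{F1} follows from \eqref{f}.

On $\{\zeta\geq1,\ z\leq b-1\}$ we have $F_1=(1-\gamma)f+\gamma f_\ell$. Since $0\leq f_\ell-f\leq f_\ell$ and $|f_\ell'-f'|\leq f_\ell/2$,
\begin{equation}\label{neck}
\begin{aligned}
LF_1&=(1-\gamma)Lf+\gamma Lf_\ell-16\gamma'(f_\ell'-f')-8\gamma''(f_\ell-f)\\
&\geq(1-\gamma)Lf+\tfrac12\gamma f_\ell .
\end{aligned}
\end{equation}
Together with \eqref{f}, this gives \eqref{F1}.

On $\{b-1\leq z\leq b\}$ we have $\zeta\geq\Lambda-1+0.999\,\ell$ and $z_0-z\leq\ell/1000$. Hence
\[
\gamma f_\ell\leq Ce^{-\zeta/128}f(z_0),\qquad\mu f\geq e^{-\ell/400}f(z_0),
\]
where the second inequality uses $0\leq(\log\mu f)'\leq5/2$. So $F_1-f$ and its first two derivatives are bounded by $Ce^{-\Lambda/128}\mu f$. For large $\Lambda$, \eqref{F1} again follows from \eqref{f}.

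The inequalities \eqref{F1} also hold for $f$, and they are preserved by convex combinations, so they hold for $F$. On $\{\zeta\leq1\}$ we also have $F\leq f_\ell$ and $LF\geq sLf_\ell\geq C^{-1}s\mu_\ell f_\ell$. This proves \eqref{margin}.

By \eqref{close} and \eqref{margin},
\[
|\tilde e|_2\leq C\delta m,\qquad|d\tilde\psi|_1\leq C\delta\sqrt m,\qquad|\Delta_0\tilde\psi|\leq C\delta m .
\]
Here we used that $\mu_\ell=1$ wherever $\beta(\zeta)$ is not locally constant. Since $m$, $F'/F$ and $F''/F$ are bounded,
\[
F^4Q(g_{\ell,s},\tilde\psi)=m-\Delta_0\tilde\psi+\Big(1-\frac{2F'}F\Big)\partial_z\tilde\psi-(q+1)|d\tilde\psi|^2_\cyl+O(\delta m)\geq\frac m2
\]
for small $\delta$. As $\mu F^{-4}$ has a positive limit at $y=0$, we have $Q>0$ there too. This proves (c) when $c=0$.

For general $c$, the remaining term of $\psi_{\ell,s,c}$ is locally constant outside the region $J=\{1\leq\zeta\leq1+(\ell+1)/8\}$. On $J$ it changes $F^4Q$ by at most $Cs(|c|+c^2)/(\ell+1)$. Also on $J$,
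\[
\gamma f_\ell\geq C^{-1}e^{-\ell/512}f(z_0),\qquad f\leq C(z_0)\,e^{-7\ell/16}.
\]
So for large $\ell$ we have $f\leq\gamma f_\ell$, and hence $F\leq2\gamma f_\ell$. By \eqref{neck}, $m\geq s/4$ on $J$. For large $\ell$ the change is therefore at most $m/4$, and $Q>0$.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

Let $\F$ have $3$-dimensional leaves and codimension $q$. We may assume that $q\geq1$, and that the leafwise metric has $R\geq1$. For $x\in X$, let $\tilde L_x$ be the universal cover of the leaf through $x$, with its basepoint. Since $X$ is compact, these manifolds are all $K$-bounded for some $K$.

\begin{lemma}\label{covers}
If $x_i\to x$ in $X$, then $\tilde L_{x_i}\to\tilde L_x$ in the pointed smooth topology, and the immersions into $X$ converge smoothly.
\end{lemma}

\begin{proof}
Every subsequence has a further subsequence along which the pointed manifolds converge to a complete manifold $L'$, and the immersions converge to a local isometry from $L'$ to the leaf through $x$. This map is a covering. So it suffices to show that $L'$ is simply connected.

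Transfer a smooth embedded loop in $L'$ to $\tilde L_{x_i}$. There it bounds a least area disk \cite{Mo}, which is immersed in its interior \cite{Gu}. In a $3$-manifold with $R\geq1$, every point of a stable minimal disk lies within a universal distance of its boundary \cite{SY}. These disks thus stay at bounded distance from the basepoints. For large $i$ they transfer back to $L'$, so the loop is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a smooth metric on $N$. A nonzero vector $v\in N_x$ extends to a parallel section over $\tilde L_x$. Let $\psi_{0,v}=2q\log|v|$ be the resulting function on $\tilde L_x$. By compactness of the unit sphere bundle of $N$, its derivatives of each order $j\geq1$ are bounded independently of $x$ and $v$.

Proposition~\ref{canonical} and Lemma~\ref{heat} give a controlled pair $(\M(\tilde L_x),\psi_v)$. Proposition~\ref{extend} then gives a metric $\hat g$ on $\tilde L_x$ that does not depend on $v$, and a function $\hat\psi_v$, with $Q(\hat g,\hat\psi_v)>0$. Let $h(x)$ be the value of $\hat g$ at the basepoint, and let $\Psi(v)$ be the value of $\hat\psi_v$ at the basepoint.

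The flow and the solution are unique, and the rule commutes with isometries. So nothing changes if we move the basepoint within $\tilde L_x$ and transport $v$ in parallel. Thus $h$ pulls back to $\hat g$ on $\tilde L_x$, and $\Psi$ restricts to $\hat\psi_v$ along the parallel section. Since $\psi_{0,\lambda v}=\psi_{0,v}+2q\log|\lambda|$, naturality gives $\Psi(\lambda v)=\Psi(v)+2q\log|\lambda|$.

Now let $(x_i,v_i)\to(x,v)$ in $N\setminus0$. By Lemma~\ref{covers}, the manifolds $\tilde L_{x_i}$ and the functions $\psi_{0,v_i}$ converge, compatibly with foliation charts. By Proposition~\ref{canonical}, the controlled pairs converge. By naturality, $\hat g$ and $\hat\psi_{v_i}$ converge smoothly near the basepoints. Hence $h$ and $\Psi$ are leafwise smooth, and Lemma~\ref{criterion} gives a metric of positive scalar curvature on $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
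The leaves have dimension at least $2$. If they have the dimension of $X$ there is nothing to prove, and if they have dimension $3$ we apply Theorem~\ref{main}. If they have dimension $2$, they are compact with finite fundamental group, by Myers' theorem. By Reeb stability, $N$ then has a holonomy invariant metric. The function $\Psi(v)=2q\log|v|$ is constant along parallel sections, and Lemma~\ref{criterion} applies to the given leafwise metric.
\end{proof}

\end{document}
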